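\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}
\newcommand{\V}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{Long-Time Storage Capacity of the Stochastic Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Data written to a magnetic medium is gradually erased by the medium's own dynamics. Goldfeld, Bresler and Polyanskiy modeled this by Glauber dynamics for the Ising model on a $\sqrt n\times\sqrt n$ grid, and measured what survives $t$ steps by the capacity $\max_{p_{X_0}}I(X_0;X_t)$. They asked whether a cold grid can hold more than one bit for a long time. They ruled this out when $X_0$ has the Gibbs distribution, the temperature is very low, and $t\ge\exp(n^{1/4+\epsilon})$.

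We answer the question for arbitrary inputs, at every positive temperature below the critical one, and from polynomial time on. Uniformly over $t\ge n^C$, the capacity is within $o(1)$ of that of a single binary symmetric channel with crossover probability $(1-\lambda^t)/2$, where $\lambda$ is the second eigenvalue of the chain. It is therefore $1+o(1)$ bits until the exponentially long time at which the magnetization reverses. The main step is to prove that, with free boundary conditions, every initial configuration relaxes to a mixture of the two phases in polynomial time.

At zero temperature we store $\Omega(n/\sqrt s)$ bits for $sn$ steps, improving on the known $\Omega(n/s)$. In particular, $\omega(\sqrt n)$ bits can be kept whenever $t=o(n^2)$. We also prove a converse with exponent $1/3$ in place of $1/2$, up to logarithms.
\end{abstract}

\section{Introduction}

\subsection{Storing Information in a Spin System}

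A magnetic memory relies on interactions between neighboring particles to protect its contents from thermal noise. The same interactions move and merge domain walls, and this destroys the written pattern. To study the net effect, Goldfeld, Bresler and Polyanskiy \cite{GBP} viewed the stochastic Ising model (SIM) as a channel. The user writes a configuration $X_0$ on the $\sqrt n\times\sqrt n$ grid. The system then makes $t$ steps of Glauber dynamics at inverse temperature $\beta$, and the user reads $X_t$. The information capacity is
\[
I_n^{(\beta)}(t):=\max_{p_{X_0}}I(X_0;X_t),
\]
and $I_n(t)$ denotes its zero-temperature version.

When $\beta$ exceeds $\beta_c=\frac12\ln(1+\sqrt2)$, the sign of the magnetization holds one bit for a time exponential in $\sqrt n$. The central question left open in \cite{GBP} is whether anything else lasts comparably long. The difficulty is that the user may write configurations of extremely small Gibbs probability, such as stripes or mazes. A converse must exclude metastability for all of them.

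\subsection{The Stochastic Ising Model at Low Temperature}

With free boundary conditions, the spectral gap of the SIM is $e^{-(\tau_\beta+o(1))\sqrt n}$, where $\tau_\beta$ is the axial surface tension. This is due to Martinelli \cite{M94} for large $\beta$, and to Cesi, Guadagni, Martinelli and Schonmann \cite{CGMS} for all $\beta>\beta_c$. The work closest to our question is that of Marcelli and Martinelli \cite{MM}. They showed, for large $\beta$, that the gap on functions invariant under a global spin flip is much larger than the full gap. Every initial state thus reaches a phase well before the phase reverses. We know of no earlier bound of the form $e^{o(\sqrt n)}$ on the time this takes.

More is known when something breaks the symmetry between the phases. Under plus boundary conditions, the mixing time bound of \cite{M94} was improved by Martinelli and Toninelli \cite{MT}, and was made quasi-polynomial by Lubetzky, Martinelli, Sly and Toninelli \cite{LMST}. Ganguly and Gheissari \cite{GG} recently proved a polynomial bound for all $\beta>\beta_c$, under plus and under diagonal Dobrushin boundary conditions. On the torus, fast convergence to the plus phase is known from the all-plus state \cite{GSi} and from strongly biased random states \cite{GSl}. In the storage problem neither the boundary nor the input selects a phase, and interfaces may end anywhere on the boundary.

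\subsection{The Storage Problem and Contributions}

\subsubsection{\underline{Positive Temperature}}
The 1-bit bound of \cite[Theorem 7]{GBP} assumes that $X_0$ has the Gibbs distribution, that $\beta$ is large, and that $t\ge n\exp(C\beta n^{1/4+\epsilon})$. Theorem~\ref{thm:main} removes the first assumption, extends the range to all $\beta>\beta_c$, and lowers the time to $n^C$. It also determines the capacity up to $o(1)$ at all later times.

The proof rests on a Poincar\'e inequality with one constant for each phase (Theorem~\ref{thm:poincare}). By planarity, every configuration lacks either a vertical minus crossing or a horizontal plus crossing. It therefore contains a monochromatic barrier across the grid. In a functional inequality we may freeze this barrier and grow the corresponding phase from it.

The growth is analyzed by induction on scales. Recursions on long thin boxes go back to \cite{MT,LMST}. Losing only a constant factor per scale, down to strips of logarithmic width, is also the plan of \cite{GG}, where it is carried out by coupling interfaces through their renewal structure. We use a different mechanism, and do not rely on the results of \cite{GG}. We work with an inequality that is monotone in the boundary condition, and whose leading constant can be reset after each scale.

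\subsubsection{\underline{Zero Temperature}}
The droplet scheme of \cite[Theorem 4]{GBP} stores $\Omega(n/s)$ bits for $sn$ steps, while stripes store $\Theta(\sqrt n)$ bits forever. It was asked there whether $\omega(\sqrt n)$ bits can outlast $n^{3/2}$ steps. Theorem~\ref{thm:zero} shows that they can. It also gives a converse, whose exponent does not match that of our scheme. Table~\ref{tab} compares the bounds.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}\hline
Regime & Result of \cite{GBP} & This paper\\\hline\hline
Positive temperature &
\begin{tabular}{c}$\le1+o(1)$ for Gibbs input,\\ large $\beta$, $t\ge\exp(n^{1/4+\epsilon})$\end{tabular} &
\begin{tabular}{c}$I_n^{(\beta)}(t)=1+o(1)$ for all $\beta>\beta_c$,\\ $n^C\le t\le e^{(\tau_\beta-\epsilon)\sqrt n}$\end{tabular}\\\hline
Zero temperature, achievability & $\Omega(\sqrt n+n/s)$ & $\Omega(\sqrt n+n/\sqrt s)$\\\hline
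Zero temperature, converse & $n$, and $O(\sqrt n)$ as $t\to\infty$ & $O\big((\sqrt n+n/s^{1/3})\log^2s\big)$\\\hline
\end{tabular}
\caption{Bounds on the stored information, in bits. Here $s=2+t/n$.}\label{tab}
\end{table}

\subsection{Organization}
Section~\ref{sec:model} defines the model and lists the known results we need at positive temperature. Section~\ref{sec:main} derives the capacity from the Poincar\'e inequality, which is proved in Section~\ref{sec:poincare}. Section~\ref{sec:zero} treats zero temperature, and Section~\ref{sec:disc} lists what remains open. The appendices contain the equilibrium estimates and the zero-temperature converse.

\section{The Model}\label{sec:model}

\subsection{Notation}
Let $L=\sqrt n$ be an integer, $\V=[L]^2$ and $\Omega=\{-1,+1\}^\V$. The site $(x,y)$ lies in column $x$ and row $y$. Paths and clusters use nearest-neighbor adjacency, while distances and diameters use the maximum norm. We write $\sigma^v$ for $\sigma$ with the spin at $v$ flipped. Information is measured in bits, and $h$ is the binary entropy function. The positive constants $c,C$ depend only on $\beta$ and may change from line to line. Throughout, $n$ is sufficiently large.

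\subsection{The Dynamics}
The Gibbs measure with free boundary conditions is $\pi(\sigma)\propto\exp\big(\beta\sum_{u\sim v}\sigma(u)\sigma(v)\big)$. One step of the chain picks a uniform site and resamples its spin from $\pi$ given the other spins. The transition kernel $P$ is an average of orthogonal projections in $L^2(\pi)$, so its eigenvalues lie in $[0,1]$. At zero temperature the chosen site follows the majority of its neighbors, with ties broken by a fair coin.

A \emph{system} $\mu$ is the measure $\pi$ conditioned on the spins of some sites. These sites are \emph{frozen} and the others are \emph{active}. The chain of $\mu$ updates each active site at rate one in continuous time. With $\cL$ its generator and $q$ its jump rates, its Dirichlet form is
\[
\cE_\mu(f):=-\mu(f\cL f)=\frac12\sum_{\sigma,\eta}\mu(\sigma)q(\sigma,\eta)\big(f(\sigma)-f(\eta)\big)^2 .
\]
For $\mu=\pi$ we have $P=I+\cL/n$.

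Order the three possible statuses of a site by: frozen minus $<$ active $<$ frozen plus. Write $\mu\le\mu'$ if the statuses are ordered in this way at every site. The standard monotone coupling then preserves the order of the two chains, and $\mu'$ stochastically dominates $\mu$.

We often partition the state space of a system into \emph{cells}, each obtained by fixing some spins and leaving the others unconstrained. The set of fixed sites may vary from cell to cell. Conditioning on a cell gives a system, and discarding the flips that leave a cell gives
\begin{equation}\label{eq:cells}
\sum_{\text{cells }\mathsf c}\mu(\mathsf c)\,\cE_{\mu(\cdot|\mathsf c)}(f)\le\cE_\mu(f).
\end{equation}

\subsection{Known Results}
Fix $\beta\in(\beta_c,\infty)$. Besides monotonicity and the random-cluster representation, we use four facts.

\begin{fact}[Cutwidth Bound \cite{M94,BKMP}]\label{f:cut}
If each connected component of the active set of a system $\mu$ lies within $k$ consecutive rows, then $\Var_\mu(f)\le ne^{Ck}\cE_\mu(f)$ for all $f$.
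\end{fact}

\begin{fact}[Decay of Dual Connections \cite{Alex}]\label{f:dual}
Consider the free random-cluster measure on $\V$ associated with $\pi$. Two dual vertices at distance $d$ are joined by a dual path crossing only closed edges of the grid with probability at most $Ce^{-cd}$.
\end{fact}

\begin{fact}[Interface Fluctuations \cite{GI}]\label{f:bridge}
Consider the Ising model on $[\ell]\times\mathbb Z$, with boundary spins plus in rows $\le0$ and minus in rows $\ge1$. Scale the interface by $1/\ell$ horizontally and $1/\sqrt\ell$ vertically. As $\ell\to\infty$, it converges in law, in the Hausdorff metric, to the graph of a nondegenerate Brownian bridge.
\end{fact}

\begin{fact}[Spectral Gap \cite{CGMS}]\label{f:gap}
The second largest eigenvalue $\lambda$ of $P$ satisfies $1-\lambda=e^{-(\tau_\beta+o(1))\sqrt n}$, with $\tau_\beta>0$.
\end{fact}

\section{1-Bit Capacity under Arbitrary Initialization}\label{sec:main}

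\begin{theorem}[Capacity from Polynomial Time On]\label{thm:main}
For every $\beta\in(\beta_c,\infty)$ there is a constant $C$ such that
\[
\lim_{n\to\infty}\ \sup_{t\ge n^C}\left|I_n^{(\beta)}(t)-\left(1-h\Big(\frac{1-\lambda^t}{2}\Big)\right)\right|=0 .
\]
In particular, for every $\epsilon>0$, we have $I_n^{(\beta)}(t)=1+o(1)$ when $n^C\le t\le e^{(\tau_\beta-\epsilon)\sqrt n}$, and $I_n^{(\beta)}(t)=o(1)$ when $t\ge e^{(\tau_\beta+\epsilon)\sqrt n}$.
\end{theorem}

To state the inequality behind this result we need to describe the two phases. The following lemma is proved in Appendix~\ref{app:eq}.

\begin{lemma}[Minus Clusters in the Plus Phase]\label{lem:small}
If $U\subseteq\V$ contains a full row, then for every integer $d\ge1$,
\[
\pi\big(\text{some minus cluster has diameter}\ge d\ \big|\ \sigma\equiv+1\text{ on }U\big)\le Cn^2e^{-cd}.
\]
\end{lemma}

Fix an integer $r$ with $\log n\le r\le C\log n$ for which this bound, at $d=r$, is at most $n^{-2}$. Call a cluster \emph{small} if its diameter is less than $r$. For $U\subseteq\V$ define the increasing event
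\[
G(U):=\{\text{every minus cluster that meets $U$ is small}\}.
\]
The two phases are represented by $G_+:=G(\V)$ and its spin flip $G_-$. Let $\mathcal C$ be the event that no minus path joins the bottom row to the top row.

\begin{theorem}[Two-Phase Poincar\'e Inequality]\label{thm:poincare}
For every $\beta\in(\beta_c,\infty)$ there is a constant $C_0$ such that every $f:\Omega\to\mathbb R$ satisfies
\[
\pi\big(\one_{\mathcal C}(f-m_+)^2\big)+\pi\big(\one_{\mathcal C^c}(f-m_-)^2\big)\le n^{C_0}\cE_\pi(f),
\qquad m_\pm:=\pi(f|G_\pm).
\]
In particular, $\Var_\pi(f)\le n^{C_0}\cE_\pi(f)$ whenever $f$ is even, that is, $f(-\sigma)=f(\sigma)$.
\end{theorem}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
On the subspace $\{m_+=m_-=0\}$, which has codimension two, Theorem~\ref{thm:poincare} gives $\pi(f^2)\le n^{C_0}\cE_\pi(f)$. By the min--max principle, the third eigenvalue of $P$ is at most $1-n^{-C_0-1}$. Let $\psi$ be an eigenfunction for $\lambda$ with $\pi(\psi^2)=1$. Since $\min_\sigma\pi(\sigma)\ge e^{-Cn}$, the spectral expansion yields
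\begin{equation}\label{eq:kernel}
\left|\frac{P^t(\sigma,\eta)}{\pi(\eta)}-1-\lambda^t\psi(\sigma)\psi(\eta)\right|\le e^{-n}
\end{equation}
for all $\sigma,\eta$ and all $t\ge t_0:=\lceil n^{C_0+3}\rceil$.

The even part of $\psi$ has mean zero and satisfies the same eigenvalue equation. It vanishes, by Fact~\ref{f:gap} and the last assertion of Theorem~\ref{thm:poincare}. Thus $\psi$ is odd. Let $M:=\psi(\sigma^\star)\ge1$ be its maximum. Applying \eqref{eq:kernel} to $P^{t_0}(\sigma^\star,-\sigma^\star)\ge0$ gives $\lambda^{t_0}M^2\le1+e^{-n}$. As $\lambda^{t_0}\to1$, we obtain $M\to1$. Hence $\bar\psi:=\psi/M$ takes values in $[-1,1]$, and $|\bar\psi|\to1$ in $\pi$-probability.

For $|u|\le1$ let
\[
J(u):=\tfrac12(1+u)\log(1+u)+\tfrac12(1-u)\log(1-u)=1-h\big(\tfrac{1-u}2\big).
\]
We use \eqref{eq:kernel} and the uniform continuity of $u\log u$ on $[0,3]$, and pair $\eta$ with $-\eta$. This gives
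\[
D\big(P^t(\sigma,\cdot)\,\|\,\pi\big)=\sum_\eta\pi(\eta)J\big(\lambda^t\bar\psi(\sigma)\bar\psi(\eta)\big)+o(1),
\]
uniformly in $\sigma$ and $t\ge t_0$. The function $J$ is even, and is increasing on $[0,1]$. So the right side is at most $J(\lambda^t)+o(1)$, and it equals $J(\lambda^t)+o(1)$ for $\sigma=\pm\sigma^\star$. Finally,
\[
I(X_0;X_t)=\mathbb E\,D\big(P^t(X_0,\cdot)\,\|\,\pi\big)-D(p_{X_t}\|\pi).
\]
This proves the upper bound for every input. For the lower bound take $X_0$ uniform on $\{\sigma^\star,-\sigma^\star\}$, in which case $D(p_{X_t}\|\pi)=o(1)$ by \eqref{eq:kernel}. The last two assertions follow from Fact~\ref{f:gap}.
\end{IEEEproof}

\begin{remark}[Operational Meaning]
By Fano's inequality, no code stores three messages for $n^C$ steps with average error probability below $0.05$.
\end{remark}

\section{Reaching a Phase in Polynomial Time}\label{sec:poincare}

This section proves Theorem~\ref{thm:poincare}. Let $T_*:=ne^{8Cr}$ be the constant of Fact~\ref{f:cut} for $k=8r$. It is polynomial in $n$.

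\subsection{Exploration and Resampling}

For $U\subseteq\V$ and $\sigma\in\Omega$, let $F(U)$ consist of $U$, the minus clusters that meet $U$, and all neighbors of these clusters. To \emph{explore from $U$} is to reveal $F=F(U)$ and the spins on it. Changing spins outside $F$ does not change the outcome, so the outcomes form a partition into cells.

Every site of $F$ with a neighbor outside $F$ is plus. Let $\tilde\sigma$ be $\sigma$ with all spins in $F$ set to plus. We shall use two consequences repeatedly.
\begin{itemize}
\item On a cell, the map $\sigma\mapsto\tilde\sigma$ identifies the conditional system and its chain with those in which $F$ is frozen plus.
\item The minus clusters of $\tilde\sigma$ are exactly the minus clusters of $\sigma$ that miss $U$.
\end{itemize}
The event $G(U)$ is a union of cells, and on it $F(U)$ lies within distance $r$ of $U$.

Call a partition \emph{thin} if, in every cell, each component of the active set lies within $8r$ consecutive rows. Given $k$ thin partitions, draw $Y_0\sim\mu$. Then draw $Y_i$ from $\mu$ conditioned on the cell of the $i$-th partition that contains $Y_{i-1}$. Each $Y_i$ has law $\mu$. Fact~\ref{f:cut} and \eqref{eq:cells} give $\mathbb E(f(Y_i)-f(Y_{i-1}))^2\le2T_*\cE_\mu(f)$, and therefore
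\begin{equation}\label{eq:thin}
\mathbb E\big(f(Y_k)-f(Y_0)\big)^2\le2k^2T_*\cE_\mu(f).
\end{equation}

\subsection{A Monotone Inequality}

\begin{definition}[Attracting Event]
An event $A$ is \emph{$(a,T)$-attracting} for a system $\mu$ if
\[
\mu(f^2)\le a\,\mu(f^2\one_A)+T\cE_\mu(f)\quad\text{for all }f.
\]
\end{definition}

\begin{lemma}[Monotonicity]\label{lem:mono}
If $A$ is increasing and $(a,T)$-attracting for $\mu$, then it is $(a,T)$-attracting for every system $\mu'\ge\mu$.
\end{lemma}
\begin{IEEEproof}
The definition says that the smallest eigenvalue of $-\cL+(a/T)\one_A$ is at least $1/T$. By the Feynman--Kac formula and the Perron--Frobenius theorem, this eigenvalue equals
\[
-\lim_{t\to\infty}\frac1t\ln\mathbb E\exp\Big(-\frac aT\int_0^t\one_A(Z_u)\,du\Big),
\]
where $Z$ is the chain of the system, started from any state. Start the chains of $\mu$ and $\mu'$ from their minimal states and couple them monotonically. The second is in $A$ whenever the first is, so its eigenvalue is at least as large.
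\end{IEEEproof}

For a base point $(x,y)\in\V$ and an integer scale $H\ge r$, define three nested boxes and a floor:
\begin{align*}
Q&:=\V\cap\big([x-H^2,x+H^2]\times(y,y+H]\big),\\
B&:=\V\cap\big([x-3H^2,x+3H^2]\times(y,y+4H]\big),\\
R&:=\V\cap\big([x-6H^2,x+6H^2]\times(y,y+8H]\big),\\
W&:=\V\cap\big([x-6H^2,x+6H^2]\times\{y\}\big).
\end{align*}
Let $\mu_B$ and $\mu_R$ be the systems with active sets $B$ and $R$, in which $W$ is frozen plus and all remaining sites are frozen minus. Then $\mu_B\le\mu_R$. The next lemma, proved in Appendix~\ref{app:eq}, says that in equilibrium the plus phase covers $Q$ with probability bounded away from zero.

\begin{lemma}[Raising the Plus Phase]\label{lem:raise}
There is $p=p(\beta)\in(0,1)$ such that $\mu_B(G(Q))\ge p$ for every base point and every $H\ge r$.
\end{lemma}

Set $a:=16/p$. Let $\mathsf P(H,T)$ be the statement that, at scale $H$ and for every base point, $G(Q)$ is $(a,T)$-attracting for $\mu_R$. The point of Lemma~\ref{lem:mono} is that this statement can be applied inside a larger system.

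\begin{lemma}[One Step of Growth]\label{lem:step}
Assume $\mathsf P(H,T)$ and fix a base point. Let $\mu$ be a system in which $R$ is active, let $U\supseteq W$, and let $E$ be an event determined by the exploration from $U$. Let $E'$ be the part of $E$ on which every minus cluster that meets $Q$ and misses $U$ is small. Then
\[
\mu(f^2\one_E)\le a\,\mu(f^2\one_{E'})+T\cE_\mu(f).
\]
In particular, this holds with $E=G(U)$ and $E'=G(U\cup Q)$.
\end{lemma}
\begin{IEEEproof}
Explore from $U$, and also reveal all spins outside $R$. On each resulting cell, the law of $\tilde\sigma$ is a system in which $W$ is frozen plus and each site of $R$ is active or frozen plus. This system is at least $\mu_R$, so $G(Q)$ is $(a,T)$-attracting for it. On a cell contained in $E$, the event $\{\tilde\sigma\in G(Q)\}$ coincides with $E'$. Sum over these cells and use \eqref{eq:cells}.
\end{IEEEproof}

\subsection{Resetting the Leading Constant}

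Each use of Lemma~\ref{lem:step} multiplies the leading constant by $a$. The next two lemmas restore it to its original value. The first shows that from $G(B)$ one can reach any increasing target that is likely under $\mu_B$.

\begin{lemma}[Sweeping]\label{lem:sweep}
Let $\phi$ be an increasing $[0,1]$-valued function on the state space of $\mu_R$, with $\mu_B(\phi)\ge p$. If $g$ vanishes on $\{\phi\ge p/2\}$, then
\[
\mu_R(g^2\one_{G(B)})\le\frac{4n}pT_*\cE_{\mu_R}(g).
\]
\end{lemma}
\begin{IEEEproof}
Go through the rows $j$ of $B$ from bottom to top. Let $U_j$ be the part of $B$ strictly above row $j+r$. At the stage for row $j$, explore from $U_j$ and resample those sites of $B\setminus F(U_j)$ that lie in rows $\ge j$. These are $k\le L$ thin resamplings for $\mu_R$.

Suppose that $Y_0\in G(B)$. The stage for row $j$ preserves $G(U_j)$, and $G(U_j)\subseteq G(U_{j+1})$. Hence $G(U_j)$ holds at that stage, and $F(U_j)$ lies strictly above row $j$.

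We construct $\eta\sim\mu_B$ row by row, keeping it below the current configuration on the completed rows. At the stage for row $j$, the new spins are distributed as in the system with $F(U_j)$ frozen plus. In that system every site of $B$ in rows $\ge j$ is active or frozen plus. It therefore dominates $\mu_B$ conditioned on the completed rows of $\eta$, and we can choose row $j$ of $\eta$ below the new row $j$. Later stages leave this row unchanged.

Outside $B$ the configuration $\eta$ is minimal, so $Y_k\ge\eta$. It follows that $\mathbb E[\phi(Y_k)|Y_0]\ge p$. Thus $\phi(Y_k)\ge p/2$, and so $g(Y_k)=0$, with conditional probability at least $p/2$. We conclude that $\frac p2\mu_R(g^2\one_{G(B)})\le\mathbb E(g(Y_k)-g(Y_0))^2$, and \eqref{eq:thin} finishes the proof.
\end{IEEEproof}

The second lemma converts such a hitting estimate into an attraction estimate. It is similar in spirit to the equivalence between mixing and hitting large sets \cite{PS}. Its proof uses the standard ground-state identity.

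\begin{lemma}[Resetting]\label{lem:reset}
Suppose that $\mu_R(g^2)\le T_1\cE_{\mu_R}(g)$ for all pairs $\phi,g$ as in Lemma~\ref{lem:sweep}. Then $G(Q)$ is $\big(a,(2+2a)T_1\big)$-attracting for $\mu_R$.
\end{lemma}
\begin{IEEEproof}
Write $\mu=\mu_R$, $\cE=\cE_\mu$ and $A=G(Q)$. Put $\kappa:=1/(2T_1)$ and
\[
\phi:=\int_0^\infty\kappa e^{-\kappa t}e^{t\cL}\one_A\,dt,\qquad\text{so that}\qquad\cL\phi=\kappa(\phi-\one_A).
\]
This function is increasing and takes values in $[0,1]$. Started from $\mu_B$, the chain of $\mu_R$ dominates the stationary chain of $\mu_B$. Hence $\mu_B(\phi)\ge\mu_B(A)\ge p$.

Expanding squares shows that any two functions $f,u$ satisfy
\begin{equation}\label{eq:ground}
\cE(fu)=-\mu(f^2u\,\cL u)+\frac12\sum_{\sigma,\eta}\mu(\sigma)q(\sigma,\eta)u(\sigma)u(\eta)\big(f(\sigma)-f(\eta)\big)^2 .
\end{equation}
First take $u=2-\phi\in[1,2]$, and replace $f$ by $f/u$. Dropping the last sum gives $\cE(f)\ge\kappa\,\mu\big(f^2(\phi-\one_A)/u\big)$, and so
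\begin{equation}\label{eq:r1}
\mu(f^2\phi)\le2\mu(f^2\one_A)+4T_1\cE(f).
\end{equation}
Next take $u=(1-2\phi/p)_+$. At states where $u>0$ we have $-\cL u\le\frac2p\cL\phi\le\kappa$. Since $0\le u\le1$, identity \eqref{eq:ground} gives $\cE(fu)\le\kappa\mu(f^2)+\cE(f)$. The hypothesis applies to $g=fu$ and yields
\begin{equation}\label{eq:r2}
\mu(f^2u^2)\le\tfrac12\mu(f^2)+T_1\cE(f).
\end{equation}
Finally, $1\le u^2+4\phi/p$. Combining this with \eqref{eq:r1} and \eqref{eq:r2}, we get
\[
\tfrac12\mu(f^2)\le\tfrac8p\mu(f^2\one_A)+\big(1+\tfrac{16}p\big)T_1\cE(f),
\]
which is the claim.
\end{IEEEproof}

\subsection{Induction on Scales}

\begin{proposition}[Constant Loss per Scale]\label{prop:scales}
There is $K=K(\beta)$ such that $\mathsf P(r,KT_*)$ holds, and $\mathsf P(H,T)$ implies $\mathsf P(8H,K(T+nT_*))$ for all $H\ge r$. Consequently, $\mathsf P(H,n^C)$ holds for some $H\ge L$.
\end{proposition}
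\begin{IEEEproof}
At scale $r$ the box $R$ has at most $8r$ rows, and $\mu_R(G(Q))\ge p$. With $m=\mu_R(f)$ we have $pm^2\le2\mu_R(f^2\one_{G(Q)})+2\Var_{\mu_R}(f)$. Since $\mu_R(f^2)=m^2+\Var_{\mu_R}(f)$, Fact~\ref{f:cut} gives the first claim.

Now assume $\mathsf P(H,T)$. Let $Q',B',R',W'$ be the sets at scale $8H$ with base point $(x,y)$. Before intersecting with $\V$, the box $B'$ has half-width $192H^2$ and height $32H$, while $R'$ has half-width $384H^2$ and height $64H$.

We cover $B'$ by a pyramid of 32 layers. For $j\in[32]$, layer $j$ is
\[
\V\cap\big([x-w_j,x+w_j]\times(y+(j-1)H,\,y+jH]\big),\qquad w_j:=(384-6j)H^2 .
\]
It is covered by the scale-$H$ boxes $Q$ whose base points are $(x+iH^2,y+(j-1)H)\in\V$ with $|i|\le384-6j$. For each of them, $R\subseteq R'$. Its floor $W$ lies in layer $j-1$, or in $W'$ when $j=1$. In total there are at most $N:=32\cdot757$ boxes.

Start from $U=W'$, for which $G(U)$ is certain under $\mu_{R'}$. Add the boxes $Q$ to $U$ one at a time, layer by layer, applying Lemma~\ref{lem:step} each time. We obtain
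\[
\mu_{R'}(g^2)\le a^N\mu_{R'}(g^2\one_{G(B')})+Na^NT\,\cE_{\mu_{R'}}(g)\quad\text{for all }g.
\]
By Lemma~\ref{lem:sweep}, the hypothesis of Lemma~\ref{lem:reset} holds at scale $8H$ with $T_1=a^N(4nT_*/p+NT)$. This proves the second claim. The third follows by iterating $O(\log n)$ times.
\end{IEEEproof}

\subsection{Mixing within a Phase}

\begin{lemma}[Variance on $G_+$]\label{lem:phase}
Every $f$ satisfies $\pi\big(\one_{G_+}(f-m_+)^2\big)\le32T_*\cE_\pi(f)$.
\end{lemma}
\begin{IEEEproof}
Let $U_1$ and $U_2$ be the unions of the rows congruent to $1$ and to $4r+1$ modulo $8r$. Let $N_i$ be the set of sites within distance $r$ of $U_i$. Exploring from $U_1$ and from $U_2$ gives two thin partitions, and we let $Y_0,Y_1,Y_2$ be the corresponding resampling sequence for $\pi$. We claim that the sequences started from any two states in $G_+$ can be coupled to have the same $Y_2$ with probability at least $1/2$.

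Write $\pi^U$ for $\pi$ conditioned to be plus on $U$. If $Y_0\in G_+$, then $Y_1$ is distributed on $N_2$ as under $\pi^F$, for some $U_1\subseteq F\subseteq N_1$. Now explore from $N_1$ under $\pi^{U_1}$. By Lemma~\ref{lem:small}, the explored set misses $N_2$ with probability at least $1-n^{-2}$. In that case the conditional law on $N_2$ dominates that under $\pi^F$. Hence
\[
0\le\pi^F(\sigma(v)=+1)-\pi^{U_1}(\sigma(v)=+1)\le n^{-2},\qquad v\in N_2 .
\]
By the monotone coupling, the two marginals on $N_2$ are within $1/n$ in total variation. The spins on $N_2$ determine whether $G(U_2)$ holds. When it does, they also determine the outcome of exploring from $U_2$. As $\pi^{U_1}(G(U_2))\ge1-n^{-2}$, two copies of $Y_1$ can be placed in the same cell of the second partition with probability at least $1-3/n$. This proves the claim.

It follows that for $\sigma,\sigma'\in G_+$,
\[
(f(\sigma)-f(\sigma'))^2\le4\,\mathbb E_\sigma(f(Y_2)-f(\sigma))^2+4\,\mathbb E_{\sigma'}(f(Y_2)-f(\sigma'))^2 .
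\]
Sum over $G_+\times G_+$ with weights $\pi(\sigma)\pi(\sigma')$. The left side becomes $2\pi(G_+)\pi(\one_{G_+}(f-m_+)^2)$. By \eqref{eq:thin}, the right side becomes at most $64\pi(G_+)T_*\cE_\pi(f)$.
\end{IEEEproof}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:poincare}]
Take $H\ge L$ and $T=n^C$ from Proposition~\ref{prop:scales}, with base point $(1,1)$. Then $W$ is the bottom row, and $Q=R$ is the rest of the grid. Let $g=f-m_+$.

Apply Lemma~\ref{lem:step} with $\mu=\pi$, $U=W$ and $E=\mathcal C$. On $\mathcal C$, the minus clusters that meet the top row miss $W$. Therefore
\[
\pi(g^2\one_{\mathcal C})\le a\,\pi(g^2\one_{G(\text{top row})})+T\cE_\pi(f).
\]
The same lemma, reflected from top to bottom, gives
\[
\pi(g^2\one_{G(\text{top row})})\le a\,\pi(g^2\one_{G_+})+T\cE_\pi(f).
\]
Together with Lemma~\ref{lem:phase}, this bounds the first term in the theorem.

On $\mathcal C^c$ a minus path joins the top to the bottom, so no plus path joins the left side to the right side. The latter event is the image of $\mathcal C$ under a quarter turn and a global spin flip. This symmetry preserves $\pi$ and $\cE_\pi$, and maps $G_+$ to $G_-$. It therefore gives the same bound for the second term. For even $f$ we have $m_+=m_-$, which gives the last assertion.
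\end{IEEEproof}

\section{Storage for Superlinear Time at Zero Temperature}\label{sec:zero}

A square droplet needs area of order $s$ to survive $sn$ steps. A segment lying on a flat interface needs only length of order $\sqrt s$, and flat interfaces can be packed three rows apart. This is the idea of the scheme below.

\begin{theorem}[Zero-Temperature Capacity]\label{thm:zero}
There are absolute constants $c,C>0$ such that, for all $t\ge0$ and with $s:=2+t/n$,
\[
c\Big(\sqrt n+\frac n{\sqrt s}\Big)\le I_n(t)\le C\Big(\sqrt n+\frac n{s^{1/3}}\Big)\log^2s .
\]
In particular, $I_n(t)=\omega(\sqrt n)$ when $t=o(n^2)$, and $I_n(t)=o(n)$ if and only if $t/n\to\infty$.
\end{theorem}
\begin{IEEEproof}
The upper bound is proved in Appendix~\ref{app:zero}. The final assertions follow from the two bounds, since $I_n(t)$ is nonincreasing in $t$.

For the lower bound, use the rows $3,6,9,\dots$ up to height $L-2$ as data rows. The other rows form bands of height at least two, which we color plus and minus alternately. Each site of a band has a strict majority of its neighbors in that band, so the bands never change.

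The two vertical neighbors of a data site have opposite spins. An update at a data site is therefore equivalent to copying a uniformly chosen horizontal neighbor. In other words, each data row is a voter model, and we can use its classical duality \cite{Lig}. Tracing the copies backward, $X_t(v)$ is the initial spin at the endpoint of a walk started from $v$. In each of $t$ steps, this walk moves with probability $1/n$ to a uniform horizontal neighbor.

Let $m=\lceil4\sqrt s\rceil$ and suppose that $2m+1\le L$. Place $\lfloor L/(2m+1)\rfloor$ disjoint blocks of length $2m+1$ in each data row, and fill each block with one independent uniform sign. The number of blocks is $k\ge cn/\sqrt s$.

Start the walk at the center of a block and stop it at distance $m$. Its displacement is a martingale with second moment at most $s$, so it reaches distance $m$ with probability at most $1/16$. Reading the center of each block thus recovers its sign with error probability at most $1/16$. Independence of the signs and Fano's inequality give $I(X_0;X_t)\ge k(1-h(1/16))$.

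The bound $I_n(t)\ge c\sqrt n$ holds for all $t$ by \cite[Theorem 2]{GBP}. It also covers the case $2m+1>L$.
\end{IEEEproof}

\section{Discussion and Future Directions}\label{sec:disc}

At every fixed positive temperature below the critical one, the phase is the only thing that the planar grid remembers beyond polynomial time. Our exponent $C$ is large and depends on $\beta$. We have not determined the true time at which the capacity falls to one bit, nor the capacity before that time. The proof uses the roughness of planar interfaces through Fact~\ref{f:bridge}. It does not extend to three dimensions, where flat interfaces are rigid at low temperature.

At zero temperature our answer is incomplete. We expect the lower bound in Theorem~\ref{thm:zero} to give the correct order, but we prove a converse only with exponent $1/3$. That converse charges for all the energy released by the dynamics. Much of this energy may come from the rapid retraction of thin stripes, and a sharper argument would presumably have to discount it.

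\appendices

\section{Proofs of Lemmas \ref{lem:small} and \ref{lem:raise}}\label{app:eq}

\subsection{Proof of Lemma \ref{lem:small}}
We may assume that $d<L$ and, by monotonicity, that $U$ is a row. The random-cluster measure wired on $U$ dominates the free one. By Fact~\ref{f:dual} and planar duality, outside an event of probability $Cn^2e^{-cd}$, every band of $d$ consecutive rows or columns is crossed lengthwise by an open path. These paths are connected to one another and to $U$, so all their spins are plus. Any connected set of diameter at least $d$ crosses one of the bands the short way, and so meets one of these paths.

\subsection{From the Strip to a Box}
In the setting of Fact~\ref{f:bridge}, let $U$ be a finite set of sites and let $k\ge1$. Let $E$ be the event that the interface $\gamma$ passes above $U$ and stays below row $k$. Now freeze all rows $\ge k$ to minus, and freeze to plus some row $j\le0$ lying below $U$. We claim that, in the resulting box,
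\begin{equation}\label{eq:strip}
\mathbb P_{\rm box}(\text{no minus path joins $U$ to the minus boundary})\ge\mathbb P_{\rm strip}(E).
\end{equation}

To see this, sample the strip. Explore the \emph{plus} clusters that meet rows $\ge k$, and set the explored sites to minus. The result is stochastically dominated by the strip measure with rows $\ge k$ frozen minus. On $E$, only plus sites above $\gamma$ have changed. Hence $\gamma$ still separates opposite spins, and no minus path crosses it. The event in \eqref{eq:strip} is increasing, so the claim holds without the plus row. Freezing that row can only raise the probability.

\subsection{Proof of Lemma \ref{lem:raise}}
Let $O:=\V\setminus(B\cup W)$ be the frozen minus set of $\mu_B$. For $U\subseteq B$, let $S(U)$ be the increasing event that no minus path joins $U$ to $O$.

Exploring from $O$ determines whether $S(Q)$ holds. Given the exploration, $\tilde\sigma$ has the law of $\pi$ conditioned to be plus on a set containing row $y$. On $S(Q)$, all minus clusters that meet $Q$ are clusters of $\tilde\sigma$. Lemma~\ref{lem:small} thus gives $\mu_B(G(Q))\ge\frac12\mu_B(S(Q))$, and it suffices to bound $\mu_B(S(Q))$ from below.

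Suppose first that $y+4H\ge L$, so that $B$ reaches the top of the grid. At most $8H$ edges join $B$ to $O$, all on the two sides of $B$. If $S(Q)$ fails, then $B$ contains a minus path of diameter at least $2H^2$. Changing $O$ to plus changes probabilities in $B$ by a factor of at most $e^{32\beta H}$. By Lemma~\ref{lem:small}, the failure probability is at most $Cn^2e^{32\beta H-2cH^2}$. This is $o(1)$ uniformly in $H\ge\log n$.

Now suppose that $y+4H<L$. Exploring from $U$ and using monotonicity gives
\begin{equation}\label{eq:chain}
\mu_B\big(S(U\cup U')\big)\ge\mu_B\big(S(U)\big)\,\mu_B\big(S(U')\,\big|\,\sigma\equiv+1\text{ on }U\big).
\end{equation}
Call $Z_i:=\{i\}\times(y,y+2H]$ the \emph{wall} in column $i$. We shall build one wall on each side of $Q$, and then fill the space between them. Set
\[
i_-:=\begin{cases}x-2H^2,&x-3H^2>1,\\1,&\text{otherwise,}\end{cases}\qquad
i_+:=\begin{cases}x+2H^2,&x+3H^2<L,\\L,&\text{otherwise.}\end{cases}
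\]
The following estimates hold with a constant $p_0=p_0(\beta)\in(0,1/2]$.

\emph{(a) A wall in the bulk.} If $i_+<L$, then $\mu_B(S(Z_{i_+}))\ge p_0$. Indeed, freeze to minus the sites of $B$ outside the columns $(x+H^2,x+3H^2]$. Apply \eqref{eq:strip} with $\ell=2H^2$, measuring heights from row $y$. We need the interface to stay below height $4H$ and to pass above the wall, which has height $2H$ and stands in the middle. By Fact~\ref{f:bridge}, this has probability bounded away from zero. The same holds for $Z_{i_-}$ if $i_->1$. Freezing the other wall to plus only increases these probabilities.

\emph{(b) A wall on the free boundary.} Suppose that $i_-=1$, and that either $i_+=L$ or $Z_{i_+}$ is frozen plus. Then $S(Z_1)$ has probability at least $1/2$.

If $Z_{i_+}$ is frozen plus, first freeze to minus all other sites of $B$ in columns $\ge i_+$. In either case the active set is a rectangle with $4H$ rows. Its law is invariant under reflection in the horizontal midline combined with a spin flip. If $S(Z_1)$ fails, a minus path joins the lower half of column 1 to the minus boundary of the rectangle. The mirror event is that a plus path joins the upper half of column 1 to the plus boundary. Two such paths would have to intersect. The two events are thus disjoint and equally likely, which proves the bound. The same argument applies with left and right exchanged.

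\emph{(c) Filling between the walls.} If $Z_{i_-}$ and $Z_{i_+}$ are frozen plus, then $S(Q)$ has probability at least $p_0$. Indeed, $Q$ lies in the columns $[i_-,i_+]$. Freeze to minus all sites of $B$ that are neither in the walls nor in the columns strictly between them. Apply \eqref{eq:strip} with $\ell=i_+-i_--1$, measuring heights from row $y+2H$. It is enough that the interface stays within $H/2$ of height zero. Since $\min(L-2,2H^2-1)\le\ell\le6H^2$, Fact~\ref{f:bridge} bounds this probability away from zero.

Use (a) for the walls in the bulk, then (b) for the walls on the boundary, and finally (c). By \eqref{eq:chain}, $\mu_B(S(Q))\ge p_0^3$. This completes the proof.

\section{Proof of the Upper Bound in Theorem \ref{thm:zero}}\label{app:zero}

We follow the entropy production method of \cite{GPV}. The qualitative role of monotone domain walls in this model appears in \cite{CDN}. In this appendix entropies use natural logarithms. We may assume $t\ge n$, since $I_n(t)\le n$ always.

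A site is \emph{tied} if exactly half of its neighbors disagree with it, and \emph{forced} if more than half do. For $f:\Omega\to\mathbb R$ define
\[
\cD(f):=\sum_\sigma\ \sum_{v\text{ tied in }\sigma}\big(f(\sigma)-f(\sigma^v)\big)^2+\sum_\sigma\ \sum_{v\text{ forced in }\sigma}f(\sigma)^2 .
\]
We show that $\cD$ is small for the square root of the law at a typical time. We then show that any such law is close, in relative entropy, to one fixed measure.

\subsection{Dissipation}
Let $\mu_k$ be the law of $X_k$ from an arbitrary initial state. We claim that
\begin{equation}\label{eq:diss}
\frac1t\sum_{k<t}\cD(\sqrt{\mu_k})\le\frac{Cn\ln s}s .
\end{equation}
Let $e(\sigma)\le2n$ count the disagreeing edges, and consider the convex functional
\[
\Phi(\mu):=\sum_\sigma\mu(\sigma)\ln\mu(\sigma)+(1+\ln s)\,\mu(e).
\]
An update at $v$ acts separately on each pair $\{\sigma,\sigma^v\}$. Let $x,y$ be the masses of the two states.

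If $v$ is tied, the masses are averaged. By Pinsker's inequality, $\Phi$ drops by at least $\frac12(\sqrt x-\sqrt y)^2$. Otherwise $v$ is forced in one of the states, say the one with mass $x$, and the masses merge. The first term of $\Phi$ then rises by at most $x\ln s+(x+y)\ln(1+1/s)$, by the Gibbs variational inequality. The second term drops by at least $(1+\ln s)x$.

Averaging over $v$ and using convexity, we get $\Phi(\mu_k)-\Phi(\mu_{k+1})\ge\cD(\sqrt{\mu_k})/(4n)-1/s$. Since $|\Phi|\le Cn\ln s$, summing over $k$ proves \eqref{eq:diss}.

\subsection{Two Hardy Inequalities}
For a site $v$ and a unit lattice vector $d$, flip the sites $v,v+d,v+2d,\dots$ of $\sigma$ in order. Set $m(\sigma,v,d)=m$ if the first $m-1$ sites are tied at their turn and the $m$-th is forced. If there is no such $m$, set $m(\sigma,v,d)=\infty$. Let
\[
V(\sigma):=\sum_{v,d}m(\sigma,v,d)^{-2}.
\]
A \emph{cross} is a dual vertex whose four surrounding spins form a checkerboard. Let $N(\sigma)$ be the number of crosses.

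\begin{lemma}[Turns and Crosses]\label{lem:hardy}
Every $f$ satisfies $\sum_\sigma f(\sigma)^2\big(V(\sigma)+N(\sigma)\big)\le C\cD(f)$.
\end{lemma}
\begin{IEEEproof}
On triples with $2\le m<\infty$, the map $(\sigma,v,d)\mapsto(\sigma^v,v+d,d)$ is injective and lowers $m$ by one. The triples with finite $m$ therefore split into chains indexed by $m=1,2,\dots$. Let $f_m$ be the values of $f$ along a chain, and put $f_0=0$. Hardy's inequality gives $\sum f_m^2/m^2\le4\sum(f_m-f_{m-1})^2$. Summing over chains yields $\sum f^2V\le16\cD(f)$.

Now consider a cross of $\sigma$. Place it at the origin, so that sites have half-integer coordinates $(i,j)$. Call a site \emph{correct} if it lies in the grid and has spin $\sigma(\frac12,\frac12)\operatorname{sign}(ij)$. Let $\rho\ge1$ be the largest integer such that all sites with $\min(|i|,|j|)<2$ and $\max(|i|,|j|)<\rho$ are correct.

After one of the eight symmetries of the lattice about the origin, one of two cases holds. Either $(\rho+\frac12,\frac12)$ is incorrect, or all eight images of this site are correct and $(\rho+\frac12,\frac32)$ is incorrect. Flipping rightward from $(\frac12,\frac12)$ gives $m=\rho$ in the first case and $m=\rho+1$ in the second. So there are at most $CV(\sigma)$ crosses with $\rho\le2$.

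Suppose $\rho\ge3$. For $z\in[\rho-1]^3$, obtain $\sigma_z$ from $\sigma$ by flipping the union of three segments:
\begin{itemize}
\item $z_1$ sites going right from $(\frac12,\frac12)$;
\item $z_2$ sites going up from $(\frac12,\frac12)$;
\item $z_3$ sites going left from $(-\frac12,-\frac12)$.
\end{itemize}
Neighboring points of the cube $[\rho-1]^3$ differ by one tied flip, and $\sigma_{(1,1,1)}$ is two tied flips from $\sigma$. In $\sigma':=\sigma_{(\rho-1,1,1)}$, flipping rightward from $(\rho-\frac12,\frac12)$ has $m\le2$.

The effective resistance between any two vertices of a three-dimensional cubic grid is bounded by an absolute constant \cite{CRRST}. Hence $f(\sigma)^2$ is at most a constant times the sum of $f(\sigma')^2$, the squared increments of $f$ over the two initial flips, and its squared increments over the edges of the cube.

We sum this over all pairs consisting of a configuration and one of its crosses. Each flip, and each terminal triple with $m\le2$, is used a bounded number of times. For the initial flips this is clear. For the others, suppose we are given $\sigma_z$, the next site to be flipped, the symmetry, and the segment being extended. If it is the first segment, follow row $\frac32$ leftward from above that site. The spin first changes at $i=\frac12$ or at $i=-\frac12$, which leaves two choices for the origin. For the second and third segments, use column $\frac32$ and row $-\frac32$ in the same way. Once the origin is known, $z$ can be read from the run lengths, and $\sigma$ is recovered. The total is therefore at most $C(\cD(f)+\sum f^2V)\le C\cD(f)$.
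\end{IEEEproof}

\subsection{Entropy in a Box}
Fix $2\le\ell\le L$. Let $Z$ be the set of sites with a coordinate in $\{1,1+\ell,1+2\ell,\dots\}\cup\{L\}$. It has $O(n/\ell)$ sites. Its complement consists of $O(n/\ell^2)$ rectangles with sides at most $\ell$.

Fix one such rectangle $B$, and fix all spins outside it. Let $\cD_B$ and $V_B$ be the parts of $\cD$ and $V$ with $v\in B$. Let $N_B$ count the crosses at corners of sites of $B$.

\begin{lemma}[Entropy in a Box]\label{lem:box}
There is a measure $\nu_B$ on $\{-1,+1\}^B$, of mass at most one and depending only on the spins in $Z$, such that every probability vector $f^2$ on $\{-1,+1\}^B$ satisfies
\[
D(f^2\|\nu_B)\le C\ell\ln\ell+C\ell^2\ln\ell\,\Big(\cD_B(f)+\sum_\sigma f(\sigma)^2(V_B+N_B)(\sigma)\Big).
\]
\end{lemma}
\begin{IEEEproof}
Call $\sigma$ \emph{clean} if $B$ has no forced site and $N_B(\sigma)=0$. Let $g=f\one_{\rm clean}$, and let $\delta$ be the mass of the unclean configurations. Then $\delta\le\sum f^2(V_B+N_B)$. At most five single flips can make a given unclean configuration clean, so $\cD_B(g)\le C(\cD_B(f)+\delta)$.

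Consider the dual edges that border a site of $B$ and separate opposite spins. Orient them with plus on the left. In a clean configuration they form disjoint simple curves. These are loops, together with at most $2\ell$ paths ending on the boundary of the rectangle.

Mark a vertical edge if the next vertical edge on its curve points the opposite way. Mark horizontal edges by the same rule. A marked edge begins a U-turn around at most $\ell$ sites of $B$ in a line. If these sites are flipped in order, each is tied or forced at its turn, and the last is forced. Distinct marked edges give distinct triples $(\sigma,v,d)$ with $m\le\ell$. There are thus at most $\ell^2V_B(\sigma)$ marked edges.

Removing the marked edges leaves monotone paths, each of length at most $2\ell$. The \emph{type} $\theta$ of $\sigma$ records the marked edges and the ordered endpoints of each of these paths. It consists of $k\le2\ell+2\ell^2V_B(\sigma)$ items, and there are at most $(C\ell^4)^k$ types with $k$ items. We can therefore choose weights $w(\theta)$, summing to at most one, with
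\begin{equation}\label{eq:type}
\ln\big(1/w(\theta(\sigma))\big)\le C\ln\ell\,\big(\ell+\ell^2V_B(\sigma)\big).
\end{equation}

Let $\Pi_\theta$ be the product of the sets of all monotone paths with the recorded endpoints. The clean configurations of type $\theta$ embed in $\Pi_\theta$. Extend $g$ by zero to the rest of $\Pi_\theta$.

In a clean configuration, exchanging two consecutive perpendicular steps of one path amounts to flipping a site $v\in B$. This site has at least two disagreeing neighbors and is not forced, so it is tied. The exchange preserves the order of the vertical steps and the order of the horizontal steps. So if $\sigma^v$ is clean, it has type $\theta$ and corresponds to the new element of $\Pi_\theta$. If it is not clean, no clean configuration corresponds to that element, and $g$ vanishes on both. Thus the squared increments of $g$, summed over all exchanges and all types, total at most $C\cD_B(g)$.

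Exchanges on one path form a symmetric exclusion process on at most $2\ell$ sites. With rate one per bond, its log-Sobolev constant is $O(\ell^2\ln\ell)$ for any number of particles \cite{DSC,LY}. By tensorization the same bound holds on $\Pi_\theta$. Writing $q_\theta\le1$ for the mass of type $\theta$, we get
\begin{equation}\label{eq:lsi}
\sum_\theta\sum_{\sigma\text{ of type }\theta}g(\sigma)^2\ln\frac{g(\sigma)^2|\Pi_\theta|}{q_\theta}\le C\ell^2\ln\ell\;\cD_B(g).
\end{equation}

Now define
\[
\nu_B(\sigma):=\tfrac12\,2^{-|B|}+\tfrac12\,\one_{\rm clean}(\sigma)\frac{w(\theta(\sigma))}{|\Pi_{\theta(\sigma)}|}.
\]
Use the first term for unclean configurations and the second for clean ones. Then $D(f^2\|\nu_B)$ is at most the sum of $\ln2+\ell^2\delta$, the left side of \eqref{eq:lsi}, and $\sum_\theta q_\theta\ln(1/w(\theta))$. The lemma follows from \eqref{eq:type} and \eqref{eq:lsi}.
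\end{IEEEproof}

\subsection{Completing the Proof}
Let $\nu:=2^{-|Z|}\prod_B\nu_B$, a measure on $\Omega$ of mass at most one. The Shannon entropy of any $X\sim\mu$ satisfies $H(X)\ge\sum_BH(X_B|X_{\V\setminus B})$. Hence $D(\mu\|\nu)$ is at most $|Z|\ln2$ plus the sum, over $B$, of the mean divergence of the conditional law of $X_B$ from $\nu_B$. Applying Lemma~\ref{lem:box} to these conditional laws, and then Lemma~\ref{lem:hardy}, gives
\[
D(\mu\|\nu)\le C\ln\ell\,\Big(\frac n\ell+\ell^2\cD(\sqrt\mu)\Big).
\]
For any input distribution, data processing and \eqref{eq:diss} now yield
\[
I(X_0;X_t)\le\frac1t\sum_{k<t}\mathbb E\,D\big(P^k(X_0,\cdot)\,\|\,\nu\big)\le C\ln\ell\,\Big(\frac n\ell+\frac{\ell^2n\ln s}s\Big).
\]
Taking $\ell=\min(\lceil s^{1/3}\rceil,L)$ proves the upper bound.

\end{document}
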